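\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Singular continuous spectrum for three particles on $\Z$]
{Singular continuous spectrum and mobility edges for three particles on $\Z$}
\author{Claude}
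\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we show that a translation invariant three-particle Schr\"odinger operator on $\Z$, with nearest neighbour hopping, a hard core and pair potentials of finite range, can have singular continuous spectrum at fixed total quasi-momentum. Thus the theorem of Mourre and of Perry, Sigal and Simon does not extend to lattices. We assume that the middle particle is the lightest. For every quasi-momentum we find an explicit interval which lies in the spectrum and contains no thresholds. Whatever the potentials, it carries no absolutely continuous spectrum and its end points are mobility edges. We then let each potential act at a single distance. For almost all values of two of the coupling constants, the spectrum in the interval is purely singular continuous for a dense $G_\delta$ set of values of the third, and dense pure point for almost every value. The proofs transfer the difference equation to the frequency torus, where it becomes a small divisor problem on a circle.
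\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Our purpose is to find out how much of the spectral theory of few-particle Schr\"odinger operators survives on a lattice. In Euclidean space, after the centre of mass has been removed, a system with short-range pair forces has no singular continuous spectrum, and its eigenvalues accumulate only at thresholds. We will show that both statements are false on $\Z$, already for three particles.

A first sign of this is given by two impenetrable particles on a half-line,
\begin{equation}\label{EQ:ex0}
H\psi(m,n)=t_2\big(\psi(m+1,n)+\psi(m-1,n)\big)+t_3\big(\psi(m,n+1)+\psi(m,n-1)\big),
\end{equation}
where $0<m<n$, and $\psi=0$ at all other points of $\Z^2$. If $t_2=t_3>0$, odd reflections reduce $H$ to the Laplacian on $\Z^2$, so the spectrum is absolutely continuous. But if $t_2>t_3>0$, the function given by $\psi(m,m+1)=(-t_3/t_2)^m$, and equal to zero elsewhere, is an eigenfunction with eigenvalue $0$. It turns out that such eigenvalues are dense in the interval $|E|<2(t_2-t_3)$, and that three local interactions can make the spectrum there purely singular continuous, see Section \ref{SEC:Ex}.

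In general we consider three particles at sites $k_1<k_2<k_3$ of $\Z$, with
\begin{equation}\label{EQ:H}
H\psi(k)=\sum_{j=1}^3t_j\big(\psi(k+e_j)+\psi(k-e_j)\big)+\sum_{i<j}V_{ij}(k_j-k_i)\psi(k).
\end{equation}
Here $e_j$ are the coordinate vectors, and the hard core means that $\psi$ is extended by zero to all other $k\in\Z^3$. The potentials $V_{ij}$ are real and finitely supported. Since $H$ commutes with simultaneous translations, it is a direct integral of operators $H(K)$ labelled by the total quasi-momentum $K$. These play the role of the Hamiltonian with the centre of mass removed, and the basic questions about them are the following.

\begin{itemize}
\item Is the singular continuous spectrum empty?
\item Are the eigenvalues locally finite away from thresholds?
\item Does Mourre's commutator method apply away from thresholds?
\end{itemize}

For the Euclidean Laplacian all three answers are positive, by the work of Mourre \cite{Mo} for three particles and of Perry, Sigal and Simon \cite{PSS} for any number. Hard cores were included in \cite{BGS}. Extensions to certain non-quadratic kinetic energies on $\R^d$ are due to Derezi\'nski \cite{De} and G\'erard \cite{Ge}, see also \cite{BrS}. On lattices, commutator methods work for one particle \cite{BS} and for two \cite{GS}. For three particles much is known about the location of the essential spectrum and about isolated eigenvalues, see e.g. \cite{Ma,ALM,La}. The lack of a theory of the continuous spectrum for three or more particles with such kinetic energies has been pointed out in \cite{DG}, \cite[Section 7.2]{BDN} and \cite{Dy}, mainly with scattering in view. As far as we know, the spectral questions above have remained open on the lattice.

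Our use of the frequency torus resembles the approach to difference equations of Botchway, Kibiti and Ruzhansky \cite{BKR}. They regard a lattice operator as a pseudo-differential operator with the compact frequency space $\T^n$, and identify it with an operator on the torus in which the two variables have exchanged roles \cite[Theorem 4.1]{BKR}. Decay on the lattice then becomes regularity on the torus, and for elliptic symbols it follows from a parametrix \cite[Theorem 3.6]{BKR}. At the energies we study the symbol is not elliptic. We recover regularity from two features of its zero set.

\begin{itemize}
\item It consists of two circles which wind around the torus. Along them the middle particle is always faster than the outer ones, so it bounces between them indefinitely.
\item Two successive collisions act on such a circle as a rotation. The equation on the torus can then be inverted by a Fourier multiplier with small divisors.
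\end{itemize}

Several ideas are borrowed. Restricting a generating function to the zero set of the symbol, and using two involutions of that curve, is the kernel method for walks in the quarter plane \cite{FIM}. Following zeros and poles along orbits is also familiar there \cite{KR,DHRS}, for spectral parameters outside the spectrum. Rotation numbers and small divisors play a similar role in the Dirichlet problem for the wave equation \cite{Jo,Ar}, for internal waves \cite{CL}, and in the Maryland model \cite{Si85}. Our last step uses the theory of rank one perturbations \cite{SW,Go,DMS}.

To state the results, we assume from now on that
\begin{equation}\label{EQ:t}
t_1\geq0,\qquad t_3>0,\qquad t_2>\max\{t_1,t_3\},
\end{equation}
so that the middle particle is the lightest. Let $W_K=(E_-(K),E_+(K))$, where
\begin{equation}\label{EQ:W}
\begin{aligned}
E_+(K)&=2\min_{s\in\R}\big(t_3\cos s+|t_1e^{-iK}+t_2e^{is}|\big),\\
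E_-(K)&=2\max_{s\in\R}\big(t_3\cos s-|t_1e^{-iK}+t_2e^{is}|\big).
\end{aligned}
\end{equation}
This interval is never empty and contains no thresholds. We prove the following.

\begin{itemize}
\item For all $K$ and all potentials, $W_K$ lies in the spectrum of $H(K)$ and carries no absolutely continuous spectrum, while there is such spectrum immediately on both sides of it (Theorem \ref{THM:edges}).
\item Let $V_{12}=g_1\one_{\{1\}}$, $V_{23}=g_2\one_{\{1\}}$ and $V_{13}=\kappa\one_{\{2\}}$. For every $K$ and almost every $(g_1,g_2)$, the spectrum in $W_K$ is purely singular continuous for a dense $G_\delta$ set of $\kappa$. For almost every $\kappa$ it is pure point, with exponentially decaying eigenfunctions (Theorem \ref{THM:sc}).
\item There are fixed potentials for which the spectrum in $W_K$ is purely singular continuous for a dense $G_\delta$ set of $K$ (Corollary \ref{COR:K}).
\end{itemize}

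So the first two questions have negative answers. So does the third, on every subinterval of $W_K$, because Mourre's theorem would make the spectrum there absolutely continuous up to finitely many eigenvalues. The hard core can be replaced by bounded pair interactions of finite range which are not multiplication operators, see Section \ref{SEC:Ex}. We do not settle the case of bounded multiplicative potentials without a hard core, nor that of $\Z^d$ with $d\geq2$.

The paper is arranged as follows. Section \ref{SEC:symbols} describes the symbol and its level curves. In Section \ref{SEC:link} we move the eigenvalue equation to the torus, and in Section \ref{SEC:decay} we deduce that its tempered solutions decay. The spectral results are obtained in Section \ref{SEC:app}, and Section \ref{SEC:Ex} contains examples.

We write $\N=\{1,2,\ldots\}$ and $\T=\R/2\pi\Z$, and $\D$ is the open unit disc.

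\section{Symbols, level curves, and rotation numbers}\label{SEC:symbols}

Put $\psi(k)=e^{iKk_1}u(y)$ with $y=(k_2-k_1,k_3-k_2)$, and let $a=t_1e^{-iK}$. Then \eqref{EQ:H} becomes the bounded self-adjoint operator on $\ell^2(\N^2)$ given by
\begin{equation}\label{EQ:HK}
\begin{aligned}
H(K)u(y)={}&\bar a\,u(y-e_1)+a\,u(y+e_1)+t_3\big(u(y+e_2)+u(y-e_2)\big)\\
&+t_2\big(u(y+e_1-e_2)+u(y-e_1+e_2)\big)+V(y)u(y).
\end{aligned}
\end{equation}
Here $V(y)=V_{12}(y_1)+V_{23}(y_2)+V_{13}(y_1+y_2)$, and $u$ is extended by zero. We use the Fourier transform
\[
\widehat u(z)=\sum_yu(y)z_1^{y_1}z_2^{y_2},\qquad z_j=e^{ip_j},
\]
and we regard functions of $z$ also as functions of $p$. The derivatives $\partial_1,\partial_2$ are taken in $p$.

\begin{defn}[Symbol]
The symbol of $H(K)$ is the Laurent polynomial
\begin{equation}\label{EQ:eps}
\eps=\frac{b_1}{z_1}+b_1^*z_1+d_1=\frac{b_2}{z_2}+b_2^*z_2+d_2,
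\end{equation}
where
\begin{align*}
b_1&=a+t_2z_2,& b_1^*&=\bar a+t_2z_2^{-1},& d_1&=t_3(z_2+z_2^{-1}),\\
b_2&=t_3+t_2z_1,& b_2^*&=t_3+t_2z_1^{-1},& d_2&=\bar az_1+az_1^{-1}.
\end{align*}
\end{defn}

On the unit circle $b_j^*=\overline{b_j}$ and $d_j$ is real. By \eqref{EQ:t}, each $b_j$ has no zeros there and has winding number one. Formula \eqref{EQ:W} says that $E\in W_K$ exactly when $|E-d_1|<2|b_1|$ on the whole unit circle. Equivalently,
\[
E_+=\min_{p_2}\max_{p_1}\eps,\qquad E_-=\max_{p_2}\min_{p_1}\eps .
\]

\begin{lemma}[Level curves]\label{LEM:curves}
The interval $W_K$ is not empty, and it does not change if $(b_1,d_1)$ is replaced by $(b_2,d_2)$ in its definition. For $E\in W_K$, the set $\{p\in\T^2:\eps(p)=E\}$ is the disjoint union of two curves
\[
\Gamma_\pm=\{(\rho_\pm(s),s):s\in\R\},
\]
on which neither $\partial_1\eps$ nor $\partial_2\eps$ vanishes. The functions $\rho_\pm$ are real analytic in $(s,E)$, and
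\[
\rho_\pm(s+2\pi)=\rho_\pm(s)+2\pi,\qquad \partial_s\rho_\pm>0,\qquad \pm\partial_E\rho_\pm>0 .
\]
\end{lemma}

In particular, $W_K$ contains no critical value of $\eps$ on $\T^2$. It contains no energy of a bound pair moving away from the third particle either. Indeed, such an energy is an eigenvalue of a finite rank diagonal perturbation of the constant half-line Jacobi matrix with entries $b_j,d_j$, so it satisfies $|E-d_j|\geq2|b_j|$. This is what we mean by the absence of thresholds.

\begin{proof}[Proof of Lemma \ref{LEM:curves}]
For distinct points $z,z'$ of the unit circle we have
\[
2|b_j(z)|+2|b_j(z')|\geq2t_2|z-z'|>|d_j(z)-d_j(z')|.
\]
The resulting strict inequality also holds for $z=z'$. Hence $W_K$ is not empty.

Let $\chi(s)$ be a continuous argument of $b_1(e^{is})$. Then $\eps=2|b_1|\cos(p_1-\chi(p_2))+d_1$, so for $E\in W_K$ the level set is given by
\[
\rho_\pm=\chi\mp\arccos\frac{E-d_1}{2|b_1|}.
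\]
These two curves are disjoint, $\pm\partial_1\eps>0$ on them, and $\pm\partial_E\rho_\pm>0$. Both $\rho_\pm$ have degree one as maps of $\T$, so they are onto.

It follows that for each $p_1$ the function $\eps(p_1,\cdot)-E$ has two distinct zeros on $\T$. It is a non-constant trigonometric polynomial of degree one, so these zeros are simple. Thus $\partial_2\eps\neq0$ on $\Gamma_\pm$, and $|E-d_2|<2|b_2|$ on the unit circle. The derivative $\partial_s\rho_\pm=-\partial_2\eps/\partial_1\eps$ never vanishes, so it is positive. Finally, the same argument with the indices exchanged shows that $|E-d_2|<2|b_2|$ on the unit circle implies $E\in W_K$.
\end{proof}

A collision of the first two particles preserves $p_2$, and a collision of the last two preserves $p_1$. Two collisions therefore act through the circle diffeomorphism
\[
T=\rho_-^{-1}\circ\rho_+ .
\]

\begin{lemma}[Rotation number]\label{LEM:rot}
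There are real analytic functions $\theta(s)=\theta(s,E)$ and $\alpha(E)$, $E\in W_K$, such that $\partial_s\theta>0$, $\theta(s+2\pi)=\theta(s)+1$ and
\begin{equation}\label{EQ:rot}
\theta(Ts)=\theta(s)+\alpha(E).
\end{equation}
Moreover, $\alpha'(E)>0$.
\end{lemma}

\begin{proof}
Let $\omega_j=(4|b_j|^2-(E-d_j)^2)^{1/2}$. Then $\omega_1$ depends only on $p_2$ and $\omega_2$ only on $p_1$, and $|\partial_j\eps|=\omega_j$ on both curves. Along each curve $\partial_1\eps\,dp_1+\partial_2\eps\,dp_2=0$, so both maps $\rho_\pm$ carry the measure $dp_2/\omega_1$ to $dp_1/\omega_2$. Hence $T$ preserves $ds/\omega_1$. We take for $\theta$ the normalised primitive of this measure, and \eqref{EQ:rot} follows.

By Lemma \ref{LEM:curves} we have $\partial_ET>0$. So, for $E'>E$ close to $E$, the map $T_{E'}$ increases the coordinate $\theta(\cdot,E)$ by at least $\alpha(E)+c(E'-E)$ at every point, with some $c>0$. Its rotation number $\alpha(E')$ is at least this large.
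\end{proof}

We also need the complex level curve. Let $P=z_1z_2(\eps-E)$, that is,
\begin{equation}\label{EQ:P}
\begin{aligned}
P&=(t_2+\bar az_2)z_1^2+\big(t_3(1+z_2^2)-Ez_2\big)z_1+z_2b_1\\
&=(t_2+t_3z_1)z_2^2+\big(a+\bar az_1^2-Ez_1\big)z_2+z_1b_2 ,
\end{aligned}
\end{equation}
and set
\[
\cA=\{z\in\D^2:P(z)=0\},\qquad O=(0,0)\in\cA .
\]
Let $\sigma_j$ be the map which replaces $z_j$ by the other root of $P$ in this variable. For instance,
\begin{equation}\label{EQ:sigma}
\sigma_1(z_1,z_2)=\Big(-z_1-\frac{t_3(1+z_2^2)-Ez_2}{t_2+\bar az_2},\;z_2\Big).
\end{equation}
The leading coefficients in \eqref{EQ:P} do not vanish on $\overline\D$, so both maps are holomorphic near $\overline\D^2$. We call $E\in W_K$ \emph{regular} if it is not a critical value of $\eps$ on $(\C\setminus\{0\})^2$. A Laurent polynomial has finitely many critical values, so all but finitely many $E\in W_K$ are regular.

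\begin{lemma}[The annulus]\label{LEM:annulus}
For $E\in W_K$, both projections $z_1,z_2:\cA\to\D$ are proper maps of degree two, and $\sigma_1,\sigma_2$ preserve $\cA$. If $E$ is regular, then $dP\neq0$ on $\cA$, and $\cA$ is an annulus with boundary $\Gamma_+\cup\Gamma_-$. In this case the group $\mathcal G$ generated by $\sigma_1$ and $\sigma_2$ is finite if $\alpha(E)\in\Q$. If $\alpha(E)\notin\Q$, all its orbits are infinite and relatively compact in $\cA$.
\end{lemma}

\begin{proof}
By Lemma \ref{LEM:curves}, if $P(z)=0$ and one coordinate of $z$ has modulus one, then so does the other. Hence the number of roots $z_1\in\D$ is constant for $z_2\in\D$. For $z_2=0$ the roots are $0$ and $-t_3/t_2$, so this number is two. For $z_1=0$ the roots are $0$ and $-a/t_2$, and the same argument applies. This proves the first assertion and identifies the boundary.

The discriminant of $P$ in $z_1$ is the polynomial
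\[
\Delta(z_2)=z_2^2\big((E-d_1)^2-4b_1b_1^*\big).
\]
The second factor is negative on the unit circle, so $\Delta$ has two zeros in $\D$. A double zero would give a point of $\cA$ with $dP=0$. Such a point has $z_2\neq0$, since $\Delta(0)=t_3^2$. It also has $z_1\neq0$, since a non-zero root of $P(0,\cdot)=z_2b_1$ is simple. It is therefore a critical point of $\eps$. So for regular $E$ the curve $\cA$ is a smooth double cover of $\D$ with two branch points, that is, an annulus.

Identify $\cA$ conformally with $\{R^{-1}<|\zeta|<R\}$. Each $\sigma_j$ is an automorphism which exchanges the boundary circles, so it has the form $\zeta\mapsto c/\zeta$ with $|c|=1$. Hence $\sigma_1\sigma_2$ is a rotation. On $\Gamma_+$, parametrised by $s$, it acts as $T$. By \eqref{EQ:rot} it has finite order exactly when $\alpha(E)\in\Q$, and the remaining assertions follow.
\end{proof}

\section{Relation between the lattice and toroidal equations}\label{SEC:link}

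By a \emph{tempered solution} we mean a polynomially bounded function $u$ on $\N^2$ which satisfies $H(K)u=Eu$ pointwise. Then $\widehat u$ is holomorphic in $\D^2$ and divisible by $z_1z_2$. The values of $u$ next to the two walls are recorded by
\[
\phi_1(z_2)=\sum_{n\geq1}u(1,n)z_2^n,\qquad \phi_2(z_1)=\sum_{n\geq1}u(n,1)z_1^n,
\]
which are holomorphic in $\D$.

Apply the hopping part of \eqref{EQ:HK} to $u$ at all points of $\Z^2$. Outside $\N^2$ the result is $a\,u(1,n)+t_2u(1,n-1)$ at $(0,n)$, it is $t_3u(n,1)+t_2u(n-1,1)$ at $(n,0)$, and it is zero elsewhere. Therefore
\begin{equation}\label{EQ:kernel}
(\eps-E)\widehat u=P\,\frac{\widehat u}{z_1z_2}=b_1\phi_1+b_2\phi_2-\widehat{Vu}\qquad\text{in }\D^2 .
\end{equation}
In particular, the right-hand side vanishes on $\cA$. We now absorb the potentials into two boundary symbols. Let $\mathcal U$ be the set where $z_1z_2b_1b_2\neq0$, which is a neighbourhood of the torus.

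\begin{thm}[Reduction to the walls]\label{THM:walls}
Let $E\in W_K$. There are rational functions $c_1,c_2$ of $z$, regular in $\mathcal U$, polynomial in $E$ and independent of $V_{13}$, with the following properties.
\begin{itemize}
\item[(i)] For every tempered solution $u$ there is a rational function $r$, regular in $\mathcal U$, such that
\begin{equation}\label{EQ:walls}
(\eps-E)\widehat u=c_1\phi_1+c_2\phi_2+r\qquad\text{in }\D^2\cap\mathcal U .
\end{equation}
\item[(ii)] On each curve $\Gamma_\pm$, the functions $c_1$ and $c_2$ have no zeros and have winding number one.
\end{itemize}
\end{thm}

Part (ii) says that the boundary symbols are elliptic on the set where $\eps-E$ is not.

\begin{proof}[Proof of Theorem \ref{THM:walls}]
Define $\varphi_n(z_2)$ by $\varphi_0=0$, $\varphi_1=1$ and
\begin{equation}\label{EQ:rec}
b_1\varphi_{n+1}+b_1^*\varphi_{n-1}+\big(d_1+V_{12}(n)-E\big)\varphi_n=0,\qquad n\geq1,
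\end{equation}
and set
\[
c_1=b_1-\sum_{n\geq1}V_{12}(n)\varphi_n(z_2)z_1^n .
\]
We define $c_2$ in the same way from $b_2,b_2^*,d_2$ and $V_{23}$.

Write $\widehat u=\sum_nU_n(z_2)z_1^n$, so that $U_0=0$ and $U_1=\phi_1$. Compare the coefficients of $z_1^n$ in \eqref{EQ:kernel}. Since $V_{23}$ and $V_{13}$ are finitely supported, the functions $U_n$ satisfy \eqref{EQ:rec} with a polynomial in $z_2$ on the right-hand side. By induction, $U_n-\varphi_n\phi_1$ is rational and regular where $z_2b_1\neq0$. Hence
\[
b_1\phi_1-\sum_nV_{12}(n)U_nz_1^n-c_1\phi_1
\]
is rational and regular in $\mathcal U$. The second wall is treated in the same way, and $V_{13}$ contributes a polynomial to \eqref{EQ:kernel}. This proves (i).

For (ii), fix $z_2$ with $|z_2|=1$, and write $b_1=|b_1|e^{i\chi}$ and $z_1=e^{i\chi}\zeta$. By \eqref{EQ:rec} the numbers $e^{i(n-1)\chi}\varphi_n$ are real. So $e^{-i\chi}c_1$ is a polynomial in $\zeta$ with real coefficients. The two roots of $\eps=E$ are complex conjugate in the variable $\zeta$, so if $c_1$ vanishes at one of them, it vanishes at both. On the other hand, \eqref{EQ:rec} gives the identity of formal series
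\[
(\eps-E)\sum_{n\geq1}\varphi_nz_1^n=c_1 .
\]
If $c_1$ vanished at both roots, the series would be a polynomial. Then $\varphi_n=0$ for large $n$, and running \eqref{EQ:rec} backwards would give $\varphi_1=0$. So $c_1$ has no zeros on $\Gamma_\pm$.

This holds with $V_{12}$ replaced by $\tau V_{12}$ for every $\tau\in[0,1]$. Hence $c_1$ has the same winding number as $b_1$, which is one. The proof for $c_2$ is the same.
\end{proof}

\section{Small divisors and decay of solutions}\label{SEC:decay}

The next result replaces elliptic regularity at the energies of $W_K$.

\begin{thm}[Decay of tempered solutions]\label{THM:decay}
There is a Borel set $Z\subset W_K$ of Hausdorff dimension zero, independent of $V_{13}$, such that for $E\in W_K\setminus Z$ every tempered solution satisfies
\[
|u(y)|\leq Ce^{-c|y|}
\]
with some $C,c>0$.
\end{thm}

\begin{proof}
\emph{The equation on the circle.} The functions $\Phi_j(s)=\phi_j(e^{is})$ are holomorphic for $\im s>0$. The maps $\rho_\pm$, $T$ and $\theta$ extend holomorphically to a strip around $\R$. Their derivatives on $\R$ are positive, so they map a thin strip above $\R$ into the upper half-plane. For $s$ in such a strip, the points $p=(\rho_\pm(s),s)$ therefore correspond to points of $\cA\cap\mathcal U$, and \eqref{EQ:walls} gives
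\begin{equation}\label{EQ:pm}
\Phi_2(\rho_\pm(s))=-q_\pm(s)\Phi_1(s)+r_\pm(s),\qquad q_\pm(s)=\frac{c_1}{c_2}(\rho_\pm(s),s).
\end{equation}
By Theorem \ref{THM:walls}, $q_\pm$ and $r_\pm$ are periodic and holomorphic near $\R$, and $q_\pm$ have no zeros and have winding number zero.

Since $\rho_-(Ts)=\rho_+(s)$, we can eliminate $\Phi_2$ from \eqref{EQ:pm}. Regarding all functions as functions of $\theta$, we obtain
\begin{equation}\label{EQ:cohom}
\Phi_1(\theta+\alpha)=M(\theta)\Phi_1(\theta)+h(\theta),\qquad 0<\im\theta<\delta,
\end{equation}
for some $\delta>0$. Here $M=q_+/(q_-\circ T)$ and $h$ are $1$-periodic and holomorphic near $\R$. The function $M$ has a periodic logarithm
\[
\log M=\sum_{n\in\Z}\ell_ne^{2\pi in\theta},
\]
which we choose to be continuous in $E$. Then $\beta(E)=\im\ell_0/2\pi$ is real analytic on $W_K$, and it depends neither on $u$ nor on $V_{13}$.

\emph{The exceptional set.} Let $Z$ be the set of $E\in W_K$ for which there is $\eta>0$ such that
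\begin{equation}\label{EQ:Z}
\min\big\{\dist(n\alpha(E),\Z),\ \dist(n\alpha(E)-\beta(E),\Z)\big\}<e^{-\eta|n|}
\end{equation}
for infinitely many $n\in\Z$. Let $J\subset W_K$ be a compact interval. By Lemma \ref{LEM:rot}, for large $|n|$ the derivatives of $n\alpha$ and $n\alpha-\beta$ are comparable to $|n|$ in absolute value on $J$. So for fixed $n$ and $\eta$, the set of $E\in J$ satisfying \eqref{EQ:Z} is covered by $O(|n|)$ intervals of length $O(e^{-\eta|n|})$. Since $\sum_n|n|e^{-\nu\eta|n|}<\infty$ for every $\nu>0$, the set $Z$ has Hausdorff dimension zero.

\emph{Regularity on the circle.} Let $E\in W_K\setminus Z$, so that in particular $\alpha\notin\Q$. The coefficients $\ell_n$ decay exponentially, and hence
\[
\xi(\theta)=\sum_{n\neq0}\frac{\ell_n}{e^{2\pi in\alpha}-1}\,e^{2\pi in\theta}
\]
is holomorphic near $\R$. It satisfies $\xi(\theta+\alpha)-\xi(\theta)=\log M(\theta)-\ell_0$. For $\Psi=e^{-\xi}\Phi_1$, equation \eqref{EQ:cohom} becomes
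\[
\Psi(\theta+\alpha)=e^{\ell_0}\Psi(\theta)+\widetilde h(\theta),
\]
with $\widetilde h$ holomorphic near $\R$. Expanding in Fourier series in a thin strip above $\R$, we find
\[
(e^{2\pi in\alpha}-e^{\ell_0})\Psi_n=\widetilde h_n .
\]
The first factor is bounded below in modulus by a constant times $\dist(n\alpha-\beta,\Z)$, and the $\widetilde h_n$ decay exponentially. As $E\notin Z$, the $\Psi_n$ decay exponentially as $n\to\pm\infty$. Thus $\phi_1$ continues holomorphically across the unit circle, and by \eqref{EQ:pm} so does $\phi_2$.

\emph{Regularity on the torus.} The right-hand side $F$ of \eqref{EQ:walls} is now holomorphic in a complex neighbourhood of $\T^2$. In a small enough neighbourhood, the zero set of $\eps-E$ consists of the two complex curves $p_1=\rho_\pm(p_2)$, and $\partial_1\eps\neq0$ on them. The function $F$ vanishes on these curves for $\im p_2>0$, and hence everywhere on them. So $F/(\eps-E)$ is holomorphic near $\T^2$. It coincides with $\widehat u$ where $\im p_1>0$ and $\im p_2>0$, so its Fourier coefficients are the numbers $u(y)$. These therefore decay exponentially.
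\end{proof}

\section{Applications}\label{SEC:app}

We now determine the spectral type of $H(K)$ in $W_K$. We write $\delta_y$ for the standard basis of $\ell^2(\N^2)$, and $\delta=\delta_{(1,1)}$.

\subsection{Mobility edges}

The following form of the expansion in generalised eigenfunctions is standard, see e.g. \cite{Si82}. We include the proof because we need the last assertion.

\begin{lemma}\label{LEM:gen}
Let $\Pi$ be an orthogonal projection commuting with $H(K)$, and let $B\subset\R$ be a Borel set with $\one_B(H(K))\Pi\neq0$. Then there is a non-zero tempered solution $u$ for some $E\in B$. If $\Pi\delta=0$, it can be chosen with $u(1,1)=0$.
\end{lemma}

\begin{proof}
Consider the measures $\nu_{yy'}(S)=\langle\delta_y,\one_S(H(K))\Pi\delta_{y'}\rangle$ and the finite measure $\nu=\sum_y|y|^{-4}\nu_{yy}$. Then $\nu(B)>0$, and each $\nu_{yy'}$ has a density $F_E(y,y')$ with respect to $\nu$. For $\nu$-almost every $E$, the matrix $F_E$ is positive semidefinite and $\sum_y|y|^{-4}F_E(y,y)=1$. Thus $F_E\neq0$ and $|F_E(y,y')|\leq|y|^2|y'|^2$. Each row of the matrix of $H(K)$ has finitely many non-zero entries, so for $\nu$-almost every $E$ every column of $F_E$ solves $H(K)u=Eu$. If $\Pi\delta=0$, all columns vanish at $(1,1)$ for $\nu$-almost every $E$.
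\end{proof}

\begin{thm}[Mobility edges]\label{THM:edges}
Assume \eqref{EQ:t}. For every $K$ and all finitely supported real potentials the following holds.
\begin{itemize}
\item[(i)] The interval $W_K$ is contained in the spectrum of $H(K)$.
\item[(ii)] In $W_K$ the spectral measure of $H(K)$ is carried by the union of the set $Z$ of Theorem \ref{THM:decay} and the set of eigenvalues. In particular, it is carried by a set of Hausdorff dimension zero, and $\sigma_{\rm ac}(H(K))\cap W_K=\emptyset$.
\item[(iii)] The intervals $[\min_{\T^2}\eps,E_-(K)]$ and $[E_+(K),\max_{\T^2}\eps]$ have positive length and are contained in $\sigma_{\rm ac}(H(K))$.
\end{itemize}
\end{thm}

\begin{proof}
Every $E\in W_K$ is a value of $\eps$ on $\T^2$. A corresponding plane wave, cut off to large squares far from both walls, gives a Weyl sequence. This proves (i).

Let $B$ be the set of points of $W_K\setminus Z$ which are not eigenvalues. By Theorem \ref{THM:decay} there is no non-zero tempered solution for $E\in B$. So $\one_B(H(K))=0$ by Lemma \ref{LEM:gen}, and (ii) follows.

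We turn to (iii). Neither of the functions $d_1\pm2|b_1|$ is constant on the unit circle, because $(C-d_1)^2$ has degree two for every constant $C$, while $|b_1|^2$ has degree at most one. So both intervals have positive length.

Let $E\in(E_+,\max\eps)$ be a non-critical value of $\eps$ on $\T^2$. By Lemma \ref{LEM:curves}, the set $\{\eps\geq E\}$ misses a circle $p_2={\rm const}$ and a circle $p_1={\rm const}$. It is thus a compact subset of an open square. At a point of this set where $p_1+p_2$ is maximal, we have $\eps=E$, and $-\nabla\eps$ is a positive multiple of $(1,1)$. For a non-critical $E\in(\min\eps,E_-)$ we find such a point by minimising $p_1+p_2$ over $\{\eps\leq E\}$.

Choose $c>0$ and a neighbourhood $\mathcal V$ of this point on which both components of $-\nabla\eps$ exceed $2c$. Let $L$ be the operator on $\ell^2(\Z^2)$ with symbol $\eps$, and let $I$ be the restriction from $\Z^2$ to $\N^2$. If $\widehat f\in C_c^\infty(\mathcal V)$, integration by parts shows that the $\ell^2$-norm of $e^{-itL}f$ on the set $\min\{y_1,y_2\}\leq ct$ decays faster than any power of $t$ as $t\to+\infty$. The operator $H(K)I-IL$ only involves sites at which $\min\{y_1,y_2\}$ is bounded above. By Cook's argument, the limit
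\[
\lim_{t\to+\infty}e^{itH(K)}Ie^{-itL}f
\]
exists. It defines an isometry on $L^2(\mathcal V)$ which intertwines $L$ and $H(K)$. Hence $E\in\sigma_{\rm ac}(H(K))$. Since this set is closed, we obtain (iii).
\end{proof}

\subsection{A cyclic vector}

For the rest of this section we take
\begin{equation}\label{EQ:pot}
V_{12}=g_1\one_{\{1\}},\qquad V_{23}=g_2\one_{\{1\}},\qquad V_{13}=\kappa\one_{\{2\}},
\end{equation}
with real $g_1,g_2,\kappa$, and we denote the operator \eqref{EQ:HK} by $H_\kappa$. The only point of $\N^2$ with $y_1+y_2=2$ is $(1,1)$. Hence the pair potential $V_{13}$ has rank one in each fibre:
\[
H_\kappa=H_0+\kappa\langle\delta,\cdot\rangle\delta .
\]

We note a simple fact, which is used in \cite{Si95} in a general form. If $J$ is a compact interval or a point, then
\begin{equation}\label{EQ:Fsigma}
\{(K,g_1,g_2,\kappa):H_\kappa\text{ has an eigenvalue in }J\}\quad\text{is an }F_\sigma\text{ set.}
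\end{equation}
Indeed, for $y\in\N^2$ and $n\in\N$, consider the parameters for which there is such an eigenfunction with $\|u\|\leq1$ and $|u(y)|\geq1/n$. They form a closed set, by weak compactness of the unit ball.

Let $\mathcal H_\delta$ be the closed span of the vectors $H_0^n\delta$, $n\geq0$.

\begin{proposition}[Cyclicity]\label{PROP:cyclic}
For every $K$ and almost every $(g_1,g_2)\in\R^2$, the range of $\one_{W_K}(H_0)$ is contained in $\mathcal H_\delta$.
\end{proposition}

Some condition on $(g_1,g_2)$ is needed, since for $g_1=g_2=0$ there are eigenvalues of infinite multiplicity, see Section \ref{SEC:Ex}.

\begin{proof}[Proof of Proposition \ref{PROP:cyclic}]
For $\kappa=0$, equation \eqref{EQ:kernel} reads
\begin{equation}\label{EQ:nn}
P\,\frac{\widehat u}{z_1z_2}=(b_1-g_1z_1)\phi_1+(b_2-g_2z_2)\phi_2 .
\end{equation}
The two coefficients are $c_1$ and $c_2$, so they do not vanish near $\Gamma_\pm$. Restricting \eqref{EQ:nn} to $\cA$, we see that if one of $\phi_1,\phi_2$ is identically zero, then so is the other, and then $u=0$.

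Let $\mathcal C$ be the set of $E\in W_K$ which are not regular or have $\alpha(E)\in\Q$. It is countable by Lemma \ref{LEM:rot}, and it does not depend on $(g_1,g_2)$.

\emph{Energies in $\mathcal C$.} Fix $E\in\mathcal C$ and $g_2$. Suppose that $u$ and $u'$ are eigenfunctions with eigenvalue $E$ for two different values $g_1$ and $g_1'$. By self-adjointness,
\[
(g_1-g_1')\sum_{n\geq1}\overline{u(1,n)}\,u'(1,n)=0 .
\]
So the sequences $u(1,\cdot)$ and $u'(1,\cdot)$ are orthogonal, and we have just seen that they are non-zero. Since $\ell^2(\N)$ is separable, $E$ is an eigenvalue for at most countably many $g_1$. By \eqref{EQ:Fsigma} and Fubini's theorem, there is a null set $N_1\subset\R^2$ outside which $H_0$ has no eigenvalue in $\mathcal C$.

\emph{Two meromorphic functions.} Let $E\in W_K\setminus\mathcal C$. On the annulus $\cA$ consider
\begin{equation}\label{EQ:m}
m_j=\frac{b_j}{z_j}=E-d_j-b_j^*z_j,\qquad j=1,2.
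\end{equation}
At every point other than $O$, one of these two expressions is regular. At $O$ we have $\partial P/\partial z_1=t_3\neq0$, so $z_2$ is a local coordinate and $z_1/z_2$ is bounded. Hence
\[
m_1=-\frac{t_3}{z_2}+O(1),\qquad m_2=\frac{t_3}{z_2}+O(1)\qquad\text{as }z_2\to0 .
\]
So each $m_j$ has exactly one pole in $\cA$, and it is simple. On $\Gamma_\pm$ we have $2\im m_j=\partial_j\eps\neq0$, so $m_j-g_j$ has winding number zero on each boundary circle. By the argument principle, $m_j-g_j$ has exactly one zero $X_j$ in $\cA$. This zero is simple, and $X_j\neq O$.

\emph{Solutions vanishing at the corner.} Suppose that for this $E$ there is a tempered solution $u\neq0$ with $u(1,1)=0$. Put $f_1=\phi_1(z_2)/z_2$ and $f_2=\phi_2(z_1)/z_1$. These are holomorphic functions on $\cA$, not identically zero, and they vanish at $O$. Moreover, $f_j\circ\sigma_j=f_j$. Dividing \eqref{EQ:nn} by $z_1z_2$, we obtain
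\[
(m_1-g_1)f_1=-(m_2-g_2)f_2\qquad\text{on }\cA .
\]
For the divisors of zeros this means that
\begin{equation}\label{EQ:div}
\operatorname{div}f_1+[X_1]=\operatorname{div}f_2+[X_2].
\end{equation}

Let $\mathcal O$ be the orbit of $O$ under $\mathcal G$. By Lemma \ref{LEM:annulus} it is infinite and relatively compact, so each $f_j$ has finitely many zeros in it. The set $\mathcal O$ is a union of fibres of the degree two map $z_2$, and $f_1$ is a function of $z_2$. So the number of zeros of $f_1$ in $\mathcal O$, counted with multiplicity, is even. The same holds for $f_2$. By \eqref{EQ:div}, either both points $X_1,X_2$ belong to $\mathcal O$, or neither does.

If neither does, then $f_1$ and $f_2$ have the same zeros in $\mathcal O$. This set of zeros is invariant under $\sigma_1$ and $\sigma_2$ and contains $O$. It is therefore all of $\mathcal O$, which is impossible. We conclude that there are words $\gamma_1,\gamma_2$ in the letters $\sigma_1,\sigma_2$ such that $\gamma_jO\neq O$ and
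\begin{equation}\label{EQ:bad}
(g_1,g_2)=\big(m_1(\gamma_1O),m_2(\gamma_2O)\big).
\end{equation}

Now fix the two words. By \eqref{EQ:sigma} and its analogue for $\sigma_2$, the points $\gamma_jO$ depend smoothly on $E\in W_K$. By \eqref{EQ:m}, the right-hand side of \eqref{EQ:bad} is a smooth function of $E$ on the open set where both points differ from $O$, and it does not involve $g_1$ or $g_2$. Its real values therefore form a null subset of $\R^2$. Let $N_2$ be the union of these null sets over the countably many pairs of words. For $(g_1,g_2)\notin N_2$ and $E\in W_K\setminus\mathcal C$, every tempered solution with $u(1,1)=0$ is zero.

\emph{Conclusion.} Let $(g_1,g_2)\notin N_1\cup N_2$, and let $\Pi$ be the projection onto $\mathcal H_\delta^\perp$. It commutes with $H_0$, and $\Pi\delta=0$. Lemma \ref{LEM:gen} gives $\one_{W_K\setminus\mathcal C}(H_0)\Pi=0$. Also $\one_{\mathcal C}(H_0)=0$, because $\mathcal C$ is countable and contains no eigenvalue. Hence $\one_{W_K}(H_0)\Pi=0$.
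\end{proof}

\subsection{Singular continuous spectrum and localisation}

We recall two results on rank one perturbations. Let $A$ be a bounded self-adjoint operator with a cyclic unit vector $\delta$, and let $A_\kappa=A+\kappa\langle\delta,\cdot\rangle\delta$.

\begin{itemize}
\item[(a)] For a dense $G_\delta$ set of $\kappa\in\R$, the operator $A_\kappa$ has no eigenvalues in $\sigma(A)$. This is the theorem of Gordon \cite{Go} and of del Rio, Makarov and Simon \cite{DMS}.
\item[(b)] If $Z\subset\R$ is a Borel set of Lebesgue measure zero, then $\one_Z(A_\kappa)=0$ for almost every $\kappa$. This is spectral averaging, see Simon and Wolff \cite{SW}.
\end{itemize}

We can now prove the main result of the paper.

\begin{thm}[Singular continuous spectrum]\label{THM:sc}
Assume \eqref{EQ:t}, and let the potentials be given by \eqref{EQ:pot}. For every $K$ and almost every $(g_1,g_2)\in\R^2$ the following holds.
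\begin{itemize}
\item[(i)] For a dense $G_\delta$ set of $\kappa\in\R$, the spectrum of $H(K)$ in $W_K$ is purely singular continuous and fills $W_K$.
\item[(ii)] For almost every $\kappa\in\R$, the spectrum of $H(K)$ in $W_K$ is pure point. The eigenvalues in $W_K$ are simple and dense, and their eigenfunctions decay exponentially.
\end{itemize}
\end{thm}

\begin{proof}
Take $(g_1,g_2)$ as in Proposition \ref{PROP:cyclic}. The subspace $\mathcal H_\delta$ reduces every $H_\kappa$. On $\mathcal H_\delta^\perp$ we have $H_\kappa=H_0$, and this part has no spectrum in the open set $W_K$. Let $A$ be the restriction of $H_0$ to $\mathcal H_\delta$. The vector $\delta$ is cyclic for every $A_\kappa$, and the parts of $H_\kappa$ and $A_\kappa$ in $W_K$ coincide. By Theorem \ref{THM:edges}(i) we have $W_K\subset\sigma(A)$.

By (a), for a dense $G_\delta$ set of $\kappa$ the operator $H_\kappa$ has no eigenvalues in $W_K$. By Theorem \ref{THM:edges}, the interval $W_K$ lies in its spectrum and carries no absolutely continuous spectrum. This proves (i).

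The set $Z$ of Theorem \ref{THM:decay} has measure zero and does not depend on $\kappa$. By (b), we have $\one_Z(H_\kappa)=0$ for almost every $\kappa$. For such $\kappa$ the spectrum in $W_K$ is pure point by Theorem \ref{THM:edges}(ii). The eigenvalues are dense by Theorem \ref{THM:edges}(i), and they are simple by cyclicity. They lie outside $Z$, so Theorem \ref{THM:decay} applies to the eigenfunctions.
\end{proof}

The potentials can also be chosen independently of the quasi-momentum.

\begin{cor}\label{COR:K}
Assume \eqref{EQ:t}. For almost every $(g_1,g_2)$ there is a dense $G_\delta$ set of $\kappa$ with the following property. The set of $K$ for which the spectrum of $H(K)$ in $W_K$ is purely singular continuous is a dense $G_\delta$ set containing $K=0$.
\end{cor}

\begin{proof}
Taking countable intersections, we can choose the parameters so that Theorem \ref{THM:sc}(i) holds for all rational $K$. By Theorem \ref{THM:edges}, it remains to check that the set of $K$ for which $H(K)$ has an eigenvalue in $W_K$ is an $F_\sigma$ set. It is the union, over compact intervals $J$ with rational end points, of the sets
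\[
\{K:J\subset W_K\}\cap\{K:H(K)\text{ has an eigenvalue in }J\}.
\]
The first set is open, since $E_\pm$ are continuous. The second is an $F_\sigma$ set by \eqref{EQ:Fsigma}.
\end{proof}

\section{Examples}\label{SEC:Ex}

We finish with three special cases.

\begin{enumerate}
\item \emph{The hard core alone.} Let all $V_{ij}$ vanish, and let $K$ be arbitrary. We claim that the spectrum in $W_K$ is pure point, that a regular $E$ is an eigenvalue exactly when $\alpha(E)\in\Q$, and that its multiplicity is then infinite.

By \eqref{EQ:kernel} we have $b_1\phi_1=-b_2\phi_2$ on $\cA$. As in the proof of Theorem \ref{THM:decay}, the function $(b_1\phi_1)(e^{is})$ is therefore invariant under $T$ in a thin strip above $\R$. If $\alpha(E)\notin\Q$, its Fourier series in $\theta$ shows that it is constant. Since $\phi_1(0)=0$, we get $\phi_1=\phi_2=0$ and $u=0$. So non-zero tempered solutions exist only for countably many $E\in W_K$, and the spectrum there is pure point by Lemma \ref{LEM:gen}.

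Now let $E$ be regular with $\alpha(E)\in\Q$, so that $\mathcal G$ is finite. The function $G=\prod_{\gamma\in\mathcal G}z_2\circ\gamma$ on $\cA$ is invariant under $\sigma_1$ and $\sigma_2$. It vanishes at $O$ and has modulus one on the boundary. Hence $G=B_1(z_2)=B_2(z_1)$, where $B_1,B_2$ are finite Blaschke products vanishing at $0$. For $n\geq1$ put
\[
\widehat u_n=z_1z_2\,\frac{B_1(z_2)^n-B_2(z_1)^n}{P(z)} .
\]
The numerator vanishes on the curve $P=0$ near $\overline\D^2$, where $dP\neq0$. So $\widehat u_n$ is holomorphic near $\overline\D^2$, and $u_n$ decays exponentially. The series of $(\eps-E)\widehat u_n$ contains no monomial with exponent in $\N^2$, which means that $H(K)u_n=Eu_n$. Setting $z_1=0$ in the numerators shows that the $u_n$ are linearly independent.

\item \emph{Two particles on a half-line.} If $t_1=0$, the first particle is a fixed wall and $H(K)$ does not depend on $K$. In the variables $m=y_1$, $n=y_1+y_2$, its hopping part is the operator \eqref{EQ:ex0}, and
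\[
W_K=\big(-2(t_2-t_3),\,2(t_2-t_3)\big).
\]
By Example (1), the operator \eqref{EQ:ex0} has dense pure point spectrum in this interval. Now add to it the potential
\[
g_1\one_{\{m=1\}}+g_2\one_{\{n-m=1\}}+\kappa\one_{\{n=2\}} .
\]
By Theorem \ref{THM:sc}, for almost every $(g_1,g_2)$ and a dense $G_\delta$ set of $\kappa$, the spectrum in the interval becomes purely singular continuous. Here no direct integral decomposition is involved.

\item \emph{Bounded interactions.} On $\ell^2(\Z^3)$, let $h_{ij}$ be the sum of the hopping terms of particles $i$ and $j$, and let $\Pi_{ij}$ be the indicator of $k_i<k_j$. For $(i,j)=(1,2)$ and $(2,3)$, the operator
\[
-\Pi_{ij}h_{ij}(1-\Pi_{ij})-(1-\Pi_{ij})h_{ij}\Pi_{ij}
\]
is a bounded self-adjoint translation invariant pair interaction, acting only when $|k_i-k_j|\leq1$. Add these two operators and the potentials to the free hopping operator on $\ell^2(\Z^3)$. The functions supported in $k_1<k_2<k_3$ form a reducing subspace, on which the resulting operator is \eqref{EQ:H}. So singular continuous spectrum filling an interval also occurs for three particles on $\Z$ with bounded pair interactions of finite range.
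\end{enumerate}

\end{document}
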